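\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,times}
\usepackage[margin=25mm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bb}{\mathrm{b}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\qed}{\hfill$\Box$\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{A sharp momentum threshold for energy-minimising fully localised solitary water waves with critical and weak surface tension}
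\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Buffoni, Groves, Sun \& Wahl\'en obtained a conditionally stable set of fully localised solitary water waves for Bond numbers $\beta>1/3$ by minimising the energy, at small fixed momentum $2\mu$, over a ball in $H^3(\R^2)$. We solve the small-momentum minimisation problem for every $\beta>0$, among all Lipschitz surface profiles of finite energy. Minimisers exist if and only if $\mu\geq\mu_\star(\beta)$. The threshold $\mu_\star(\beta)$ vanishes precisely when $\beta\geq1/3$, and it is asymptotic to a positive multiple of $(1/3-\beta)^2$ as $\beta\uparrow1/3$; the multiple is given by the best constant in an inequality associated with the fifth-order KP equation. The minimisers are smooth solitary waves, and they form a stable set, even at the threshold, without any \emph{a priori} bound on higher norms. In particular there are smooth, stable fully localised waves at the critical Bond number and for an interval of Bond numbers below it. We also show that, for each $\beta>0$, this problem has no minimiser when $\mu$ is large.
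\end{abstract}

\section{Introduction}

\subsection{The hydrodynamic problem}

Consider an irrotational perfect fluid which occupies the region $\Omega_\eta=\{0<y<1+\eta(x,z,t)\}$ and moves under gravity and surface tension. In dimensionless variables its velocity potential $\phi$ is harmonic, satisfies $\phi_y=0$ at $y=0$, and obeys
\begin{equation}\label{WW}
\eta_t=\phi_y-\eta_x\phi_x-\eta_z\phi_z,\qquad
\phi_t+\tfrac12|\nabla\phi|^2+\eta=\beta\,\mathrm{div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}
\end{equation}
at $y=1+\eta$, where $\beta>0$ is the Bond number. A \emph{fully localised solitary wave} of speed $\nu$ is a non-trivial solution which depends upon $x$ and $t$ through $x+\nu t$ and whose profile $\eta$ decays in all horizontal directions. The energy and momentum
$$
\EE(\eta,\phi)=\frac12\int_{\Omega_\eta}|\nabla\phi|^2+\KK(\eta),\qquad
\II(\eta,\phi)=\int_{\R^2}\eta_x\,\phi|_{y=1+\eta}
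$$
are conserved; here
$$
\KK(\eta)=\int_{\R^2}\left\{\tfrac12\eta^2+\beta F(\nabla\eta)\right\},\qquad F(p)=\sqrt{1+|p|^2}-1 .
$$
The least phase speed $\nu_0$ of linear waves is given by
$$
\nu_0^2=\min_{r\geq0}\frac{1+\beta r^2}{r\coth r}.
$$
The minimum is attained at a single wave number $\kappa$. For $\beta\geq1/3$ one has $\kappa=0$ and $\nu_0=1$, while for weak surface tension ($\beta<1/3$) one has $\kappa>0$ and $\nu_0<1$.

Fully localised waves were first constructed by Groves \& Sun \cite{GS} for $\beta>1/3$. In the same regime Buffoni, Groves, Sun \& Wahl\'en \cite{BGSW} showed that $\EE$ has minimisers subject to $\II=2\mu$, for small $\mu$, when $\eta$ is confined to a small ball in $H^3(\R^2)$. They also proved that the set of minimisers is stable for as long as the perturbed solution remains in this ball. Gui, Lai, Liu, Wei \& Yang \cite{GLLWY} have since established the orbital stability of individual waves modelled on the KP-I lump, again for strong surface tension and under an \emph{a priori} bound.

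For $\beta<1/3$ Buffoni, Groves \& Wahl\'en \cite{BGW} found fully localised waves by reduction to a perturbed Davey-Stewartson functional; their method makes no assertion about stability. Formal and numerical studies (Akylas \& Cho \cite{AC}, and Wang \& Milewski \cite{WM} for deep water) indicate that such wave packets are unstable, and that stability sets in only at a positive distance from the bifurcation point. The present paper gives a rigorous existence theory for stable waves when $\beta$ is equal to or slightly less than $1/3$, and determines exactly which small momenta are carried by minimisers.

\subsection{Constrained minimisation and energetic stability}

We allow all profiles in
$$
X=\{\eta\in H^1(\R^2)\cap W^{1,\infty}(\R^2):\ \inf\eta>-1\},
$$
with no restriction on their size or slope. A \emph{state} is a pair $(\eta,\phi)$ in which $\eta\in X$ and $\phi$ lies in the completion of $C_0^\infty(\R^3)|_{\Omega_\eta}$ with respect to $\|\nabla\phi\|_{L^2(\Omega_\eta)}$. States are compared using the energy distance
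$$
d\big((\eta,\phi),(\tilde\eta,\tilde\phi)\big)=\|\eta-\tilde\eta\|_{L^2}+\|\nabla\eta-\nabla\tilde\eta\|_{L^1+L^2}
+\|1_{\Omega_\eta}\nabla\phi-1_{\Omega_{\tilde\eta}}\nabla\tilde\phi\|_{L^2(\R^3)},
$$
whose second term reflects the linear growth of $F$. Let $S_\mu$ be the set of states with $\II=2\mu$, let $c_\mu$ be the infimum of $\EE$ over $S_\mu$, and let $D_\mu$ be the set of minimisers. Define
$$
\mu_\star(\beta)=\inf\{\mu>0:\ c_\mu<2\nu_0\mu\}.
$$
A sequence of states is said to \emph{vanish} if $\sup_{p\in\R^2}\|\eta_n\|_{L^2(B_1(p))}\to0$. We write $\|\cdot\|_r$ for the norm of $H^r(\R^2)$ and use the unitary Fourier transform. Finally, set
\begin{equation}\label{model}
\QQ_0(u)=\int_{\R^2}q|\hat u|^2\dd k,\qquad q(k)=(k_1^2-1)^2+\frac{k_2^2}{k_1^2},\qquad
\RR(u)=\frac{\|u\|_0^2\,\QQ_0(u)^2}{(\int u^3)^2},
\end{equation}
and let $m_\star$ be the infimum of $\RR$ over the real functions $u\in L^2(\R^2)$ with $\QQ_0(u)<\infty$ and $\int u^3\neq0$.

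\begin{theorem}\label{main}
Choose $0<\beta_1<1/3<\beta_2$. There exists $\mu_0>0$ such that (i) and (ii) hold for all $\beta\in[\beta_1,\beta_2]$ and $\mu\in(0,\mu_0)$.
\begin{itemize}
\item[(i)] The set $D_\mu$ is non-empty if and only if $\mu\geq\mu_\star(\beta)$. Its elements are smooth fully localised solitary waves with speed $\nu<\nu_0$, and they satisfy $\|\eta\|_j^2\leq C_j\mu$ for each $j\in\mathbb N$.
\item[(ii)] If $\mu>\mu_\star(\beta)$, every minimising sequence for $\EE$ over $S_\mu$ has a subsequence which converges with respect to $d$, after horizontal translations, to an element of $D_\mu$. If $\mu=\mu_\star(\beta)$, the same is true of every minimising sequence which does not vanish.
\end{itemize}
Furthermore, the following statements hold.
\begin{itemize}
\item[(iii)] One has $\mu_\star(\beta)=0$ for $\beta\geq1/3$ and $0<\mu_\star(\beta)<\infty$ for $0<\beta<1/3$. Moreover $0<m_\star<10.48$ and
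$$
\mu_\star(\beta)=\left(\frac{3\sqrt5}{8}\,m_\star+o(1)\right)\left(\frac13-\beta\right)^2\qquad\mbox{as }\beta\uparrow\frac13 .
$$
\item[(iv)] For each $\beta>0$ the set $D_\mu$ is empty for all $\mu\in(0,\mu_\star(\beta))$ and for all sufficiently large $\mu$.
\end{itemize}
\end{theorem}

Since $\mu_0$ does not depend upon $\beta\in[\beta_1,\beta_2]$, part (iii) shows that $\mu_\star(\beta)<\mu_0$ throughout a neighbourhood of $\beta=1/3$. The proviso in part (ii) is necessary, because vanishing minimising sequences do exist at a positive threshold. They do not, however, destroy stability.

\begin{theorem}\label{stab}
Suppose that $\beta\in[\beta_1,\beta_2]$, $\mu\in(0,\mu_0)$ and $\mu\geq\mu_\star(\beta)$. To each $\varepsilon>0$ corresponds $\delta>0$ with the following property. Let $U(t)$, $0\leq t<T\leq\infty$, be a $d$-continuous curve of states with $\EE(U(t))\leq\EE(U(0))$ and $\II(U(t))=\II(U(0))$. If $d(U(0),D_\mu)<\delta$, then $d(U(t),D_\mu)<\varepsilon$ for all $t\in[0,T)$.
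\end{theorem}

For $\beta>1/3$ and small $\mu$, the bound on $\|\eta\|_3$ shows that $D_\mu$ is the set of waves found in \cite{BGSW}. The $H^r$-estimates ($r<3$) given there for profiles which are bounded in $H^3(\R^2)$ follow from ours by interpolation.

Theorem \ref{stab} concerns the set $D_\mu$ as a whole, and applies to a solution of \eqref{WW} during its interval of existence; we prove neither uniqueness of minimisers nor global well-posedness. We also leave open whether $D_\mu$ is non-empty for some intermediate $\mu$ when $\beta$ is far below $1/3$. Part (iv) refers to surfaces which are Lipschitz graphs and stay clear of the bottom.

\subsection{Outline of the proof}

As in Buffoni \cite{B} and \cite{BGSW}, we first minimise over $\phi$. A dilation in the $z$-direction then supplies the strict inequality needed to exclude dichotomy, for all $\beta$ at once (Section \ref{setting}). In Section \ref{MS} we show that a state of small energy can be replaced by one with a nearly flat $C^{1,\alpha}$ surface, with a quantified saving of energy. The use of a penalised problem to pass from rough to regular competitors is familiar from the theory of strained films (Fusco \& Morini \cite{FM}). Compactness follows by the methods of Lions \cite{L} and Brezis \& Lieb \cite{BL}.

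Section \ref{threshold} treats the threshold. We estimate every error term by a small multiple of the degenerate quadratic part of the problem, and thereby reduce matters to the quotient $\RR$. (Fern\'andez \emph{et al.}\ \cite{FJMM} relate mass thresholds to quotients of this kind for the biharmonic Schr\"odinger equation.) The threshold is attained because an explicit function has $\RR<10.48$, whereas $\RR>10.6$ for slowly modulated wave packets. Stability is proved in Section \ref{stability}.

Unless otherwise stated, $\beta\in[\beta_1,\beta_2]$ and the positive constants $c$, $C$ depend only upon $\beta_1$ and $\beta_2$. The number $\mu_0$ is reduced finitely many times.

\section{The functional-analytic setting}\label{setting}

\subsection{The functionals $\LL$ and $\JJ_\mu$}

For $\phi\in C_0^\infty(\R^3)$ the divergence theorem gives
\begin{equation}\label{bulk}
\II(\eta,\phi)=-\int_{\Omega_\eta}\phi_x .
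\end{equation}
Write $\Sigma=\Omega_0$ and $u(x,y,z)=\phi(x,y(1+\eta),z)$, and let a prime denote the horizontal part of a vector. Then
$$
\int_{\Omega_\eta}|\nabla\phi|^2=\int_\Sigma A(\eta)\nabla u\cdot\nabla u,\qquad \II(\eta,\phi)=\int_\Sigma s(\eta)\cdot\nabla u,
$$
where
$$
A(\eta)\xi\cdot\xi=(1+\eta)\left|\xi'-\frac{y\xi_y\nabla\eta}{1+\eta}\right|^2+\frac{\xi_y^2}{1+\eta},\qquad
s(\eta)=\nabla u^0,\quad \hat u^0=\frac{\ii k_1\cosh|k|y}{|k|\sinh|k|}\hat\eta .
$$
In particular $\II$ extends continuously to all admissible $\phi$, and
\begin{equation}\label{defL}
\LL(\eta)=\max_\phi\left\{\II(\eta,\phi)-\frac12\int_{\Omega_\eta}|\nabla\phi|^2\right\}
\end{equation}
is attained at a unique potential $\phi_\eta$. This potential is harmonic, with zero flux at the bottom and flux $\eta_x$ at the surface. For $\eta\neq0$ one has $\LL(\eta)>0$, and the state in $S_\mu$ with profile $\eta$ and least energy is
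$$
U_\mu(\eta)=\left(\eta,\frac{\mu}{\LL(\eta)}\phi_\eta\right),\qquad\mbox{with energy}\qquad
\JJ_\mu(\eta)=\KK(\eta)+\frac{\mu^2}{\LL(\eta)} .
$$
The flattened formulation shows that $\LL$ and $U_\mu$ are continuous with respect to the norm of $H^1\cap W^{1,\infty}$.

Let $K^0$ and $L^0$ be the Fourier multipliers with symbols $k_1^2|k|^{-1}\coth|k|$ and $k_1k_2|k|^{-1}\coth|k|$, and define
$$
\KK_2(\eta)=\frac12\int(\eta^2+\beta|\nabla\eta|^2),\qquad \LL_2(\eta)=\frac12\int\eta K^0\eta=\frac12\int_\Sigma|s(\eta)|^2,
$$
$$
\LL_3(\eta)=\frac12\int\eta\left\{\eta_x^2-(K^0\eta)^2-(L^0\eta)^2\right\}.
$$
The definition of $\nu_0$ implies that $\KK_2\geq\nu_0^2\LL_2$.

\begin{lemma}\label{expand}
If $\eta\in X$ and $\|\eta\|_{1,\infty}\leq\frac12$, then $|\KK-\KK_2|\leq C\|\eta\|_{1,\infty}\KK_2$ and $|\LL-\LL_2|\leq C\|\eta\|_{1,\infty}\LL_2$. Furthermore
$$
|\KK-\KK_2|\leq C\int_{\R^2}|\nabla\eta|^4,\qquad |\LL-\LL_2-\LL_3|\leq C\int_\Sigma(\eta^2+|\nabla\eta|^2)|s(\eta)|^2 .
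$$
\end{lemma}
{\bf Proof.} The estimates for $\KK$ are elementary. Choosing $u=u^0$ in \eqref{defL} for a lower bound and maximising pointwise for an upper bound, we obtain
$$
\int_\Sigma\left\{|s|^2-\tfrac12As\cdot s\right\}\ \leq\ \LL(\eta)\ \leq\ \frac12\int_\Sigma A^{-1}s\cdot s .
$$
Now $A^{\pm1}=I\pm A_1+O(\eta^2+|\nabla\eta|^2)$, where $A_1\xi\cdot\xi=\eta(|\xi'|^2-\xi_y^2)-2y\xi_y\nabla\eta\cdot\xi'$. Because $u^0$ is harmonic, an integration by parts gives
$$
-\frac12\int_\Sigma A_1s\cdot s=-\frac12\int_\Sigma\eta\,\partial_y\big[y(|s'|^2-s_y^2)\big]=\LL_3(\eta).\eqno\Box
$$

\begin{lemma}\label{split}
Suppose that $\{\zeta_n\}$ is bounded in $C^{1,\alpha}(\R^2)$ for some $\alpha>0$, that $\|\zeta_n\|_{1,\infty}\leq\frac14$, and that $\zeta_n\rightharpoonup\zeta$ in $H^1(\R^2)$. Then $r_n=\zeta_n-\zeta$ satisfies
$$
\KK(\zeta_n)=\KK(\zeta)+\KK(r_n)+o(1),\qquad \LL(\zeta_n)=\LL(\zeta)+\LL(r_n)+o(1).
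$$
\end{lemma}
{\bf Proof.} Note that $r_n\to0$ locally in $C^1$, and that $\zeta$ and $\nabla\zeta$ tend to zero at infinity. The first assertion follows from $|F(p+\tilde p)-F(p)-F(\tilde p)|\leq|p||\tilde p|$.

Let $u$ and $u_n$ be the flattened versions of $\phi_\zeta$ and $\phi_{r_n}$, so that
$$
\int_\Sigma A(r_n)\nabla u_n\cdot\nabla\xi=\int_{\R^2}\partial_xr_n\,\xi|_{y=1}
$$
for all test functions $\xi$. Passing to the limit shows that $\nabla u_n\rightharpoonup0$ in $L^2(\Sigma)$. On a bounded cylinder we therefore have $u_n-a_n\to0$ in $L^2$, where $a_n$ is the mean of $u_n$. The choice $\xi=\chi^2(u_n-a_n)$, with a cut-off function $\chi$, now yields $\nabla u_n\to0$ in $L^2_{\mathrm{loc}}(\bar\Sigma)$. Since $|A(\zeta_n)-A(r_n)|\leq C(|\zeta|+|\nabla\zeta|)$, it follows that
$$
(A(\zeta_n)-A(\zeta))\nabla u+(A(\zeta_n)-A(r_n))\nabla u_n\to0\quad\mbox{in }L^2(\Sigma).
$$
The flattened version of $\phi_{\zeta_n}$ thus has gradient $\nabla u+\nabla u_n+o(1)$, and
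$$
2\LL(\zeta_n)=\int_\Sigma(s(\zeta)+s(r_n))\cdot(\nabla u+\nabla u_n)+o(1)=2\LL(\zeta)+2\LL(r_n)+o(1).\eqno\Box
$$

\subsection{The infimum $c_\mu$}

\begin{proposition}\label{cmu}
The following statements hold for each $\beta>0$.
\begin{itemize}
\item[(i)] $c_\mu\leq2\nu_0\mu$ for all $\mu>0$.
\item[(ii)] $c_{\lambda\mu}<\lambda\JJ_\mu(\eta)$ for all $\mu>0$, $\lambda>1$ and $\eta\in X\setminus\{0\}$.
\item[(iii)] If $\eta$ minimises $\JJ_\mu$, then $\nu:=\mu/\LL(\eta)<\nu_0$.
\item[(iv)] $c_\mu/\mu\to0$ as $\mu\to\infty$.
\end{itemize}
\end{proposition}
{\bf Proof.} (i) Choose $\eta_n$ with $\LL_2(\eta_n)=\mu/\nu_0$ and Fourier support in the set where $||k|-\kappa|<1/n$ and $|k_2|<|k_1|/n$. Then $\|\eta_n\|_{1,\infty}\to0$ and $\KK_2(\eta_n)\to\nu_0\mu$, so that $\JJ_\mu(\eta_n)\to2\nu_0\mu$. (This sequence vanishes.)

(ii) Set $\eta^\lambda(x,z)=\eta(x,z/\lambda)$. Dilating $\phi_\eta$ in the same way, we find from \eqref{defL} that $\LL(\eta^\lambda)\geq\lambda\LL(\eta)$. Since $\eta_z\not\equiv0$, we also have
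$$
\KK(\eta^\lambda)=\lambda\int\left\{\tfrac12\eta^2+\beta F(\eta_x,\lambda^{-1}\eta_z)\right\}<\lambda\KK(\eta).
$$

(iii) The inequality $\JJ_\mu(\eta)\leq\KK(\eta^\lambda)+\mu^2/(\lambda\LL(\eta))$ holds for $\lambda\geq1$, with equality at $\lambda=1$. Differentiation gives
$$
\KK(\eta)-\frac{\mu^2}{\LL(\eta)}\geq\beta\int\frac{\eta_z^2}{\sqrt{1+|\nabla\eta|^2}}>0,
$$
whence $2\nu\mu<c_\mu\leq2\nu_0\mu$.

(iv) Take $\chi\in C_0^\infty(-2,2)$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-1,1]$. For $R\geq2$ consider the trench
$$
\eta=-(1-R^{-1})\chi(x)\chi(z/2R),\qquad \phi=\max\{-1,\min\{x,1\}\}\,\chi(x/R)\chi(z/R).
$$
One has $\KK(\eta)\leq CR$, $\II(\eta,\phi)\geq cR$ and $\int_{\Omega_\eta}|\nabla\phi|^2\leq C$, so that $\LL(\eta)\geq cR^2$. Therefore $c_\mu/\mu\leq CR^{-1/2}$ at $\mu=(\KK(\eta)\LL(\eta))^{1/2}$, and $c_\mu/\mu$ is non-increasing by (ii).\qed

\begin{corollary}\label{mustar}
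The function $\mu\mapsto c_\mu$ is continuous and $\mu_\star$ is finite. One has $c_\mu=2\nu_0\mu$ for $\mu\leq\mu_\star$ and $c_\mu<2\nu_0\mu$ for $\mu>\mu_\star$, and $D_\mu$ is empty for $\mu<\mu_\star$. Moreover $\mu_\star(\beta)=0$ for $\beta\geq1/3$.
\end{corollary}
{\bf Proof.} The statements about $c_\mu$ and the finiteness of $\mu_\star$ follow from parts (i) and (iv) above, because $c_\mu$ is non-decreasing and $c_\mu/\mu$ is non-increasing. If $c_\mu$ is attained, then $c_{\lambda\mu}<2\nu_0\lambda\mu$ for all $\lambda>1$ by (ii), so that $\mu\geq\mu_\star$.

For $\beta>1/3$ and each small $\mu$, a small profile $\eta\in C_0^\infty(\R^2)$ with $\JJ_\mu(\eta)<2\mu$ is constructed in \cite[Appendix B]{BGSW}. Lowering $\beta$ to $1/3$ decreases $\JJ_\mu(\eta)$ and leaves $\nu_0=1$ unchanged.\qed

\section{Minimising sequences}\label{MS}

\subsection{Smoothing the free surface}

Write $\NN(w)=\int_{\R^2}(w^2+\min\{|\nabla w|,|\nabla w|^2\})$.

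\begin{lemma}\label{prox}
There exists $\alpha\in(0,\frac12)$ such that for each $\eta\in X$ and $\Lambda>0$ one can find $\zeta$ with
$$
\|\zeta\|_{C^{1,2\alpha}}\leq C\Lambda,\qquad\|\zeta\|_1^2\leq C(1+\Lambda)\KK(\eta)
$$
and the following property: if $\|\nabla\zeta\|_\infty\leq1$, then $w=\eta-\zeta$ satisfies
\begin{equation}\label{gain}
\KK(\eta)\geq\KK(\zeta)+\Lambda\|w\|_{L^1}+c\,\NN(w).
\end{equation}
\end{lemma}
{\bf Proof.} Fix a smooth, uniformly convex function $\tilde F$ with bounded Hessian which equals $F$ on the unit disc. Let $\zeta$ minimise the convex functional $\int\{\frac12\zeta^2+\beta\tilde F(\nabla\zeta)+\Lambda|\zeta-\eta|\}$ over $H^1(\R^2)$, and put $H=\zeta-\beta\,\mathrm{div}\,D\tilde F(\nabla\zeta)$. Variations in the directions $\xi\in H^1\cap L^1$ and $\pm w$ show that
$$
|\langle H,\xi\rangle|\leq\Lambda\|\xi\|_{L^1},\qquad\langle H,w\rangle=\Lambda\|w\|_{L^1}.
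$$
Hence $|H|\leq\Lambda$, and the choices $\xi=(\pm\zeta-\Lambda)^+$ give $|\zeta|\leq\Lambda$. By Caccioppoli's inequality the $L^2$-norm of $\nabla\zeta$ on unit discs is at most $C\Lambda$, and difference quotients show that $\zeta\in H^2_{\mathrm{loc}}$. Each first derivative $\partial\zeta$ solves
$$
\beta\,\mathrm{div}(D^2\tilde F(\nabla\zeta)\nabla\partial\zeta)=\partial(\zeta-H),
$$
so the De Giorgi-Nash estimate \cite[Theorem 8.24]{GT} yields the H\"older bound. Treating the sets $\{|\nabla\eta|\leq1\}$ and $\{|\nabla\eta|>1\}$ separately, we find that
$$
c\|\zeta\|_1^2\leq\langle H,\zeta\rangle\leq\langle H,\eta\rangle\leq C\|\zeta\|_1\KK(\eta)^{1/2}+C\Lambda\KK(\eta),
$$
which gives the second bound. Finally, $F(p+\tilde p)\geq F(p)+DF(p)\cdot\tilde p+c\min\{|\tilde p|,|\tilde p|^2\}$ for $|p|\leq1$. If $|\nabla\zeta|\leq1$ it follows that $\KK(\eta)\geq\KK(\zeta)+\langle H,w\rangle+c\,\NN(w)$.\qed

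The next lemma, which is proved in Appendix A, is used to compare $\LL(\eta)$ with $\LL(\zeta)$. It adapts to our geometry an idea from the theory of functions with small jump sets (De Giorgi, Carriero \& Leaci \cite{DCL}, Cagnetti, Chambolle \& Scardia \cite{CCS}). Its constants are absolute, and in particular do not depend upon the slope of $\eta$. We write $\psi_\bb=\psi|_{y=0}$.

\begin{lemma}\label{fill}
Suppose that $\eta,\zeta\in X$, $\|\zeta\|_{1,\infty}\leq\frac14$ and $w=\eta-\zeta\in L^1$. There are a set $\omega\subset\Omega_\zeta$, containing almost all of $\Omega_\zeta\setminus\Omega_\eta$, and a finite union $\Gamma\subset\R^2$ of unit squares with
$$
|\omega|\leq C\big(\|w\|_{L^1}+\min\{\NN(w),\NN(w)^{3/2}\}\big),\qquad|\Gamma|\leq C|\omega|
$$
and the following property. For each Lipschitz function $\psi$ on $\Omega_\zeta$ there is a Lipschitz function $\tilde\psi$ such that $\tilde\psi-\psi$ is bounded and vanishes outside $\omega$, and
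$$
\int_\omega|\nabla\tilde\psi|^2\leq C\int_{\Omega_\zeta\cap\Omega_\eta}|\nabla\psi|^2+C\int_\Gamma|\nabla\psi_\bb|^2 .
$$
\end{lemma}

We call $\zeta$ \emph{nearly flat} if $\|\zeta\|_{C^{1,\alpha}}+\|\zeta\|_1\leq\delta_0$. The number $\delta_0$ is fixed so that this condition implies $\|\zeta\|_{1,\infty}\leq\frac14$ and $|\nabla\phi_\zeta|\leq1$. Such a choice is possible by the Schauder estimate $\|\nabla\phi_\zeta\|_{C^\alpha}\leq C(\|\zeta_x\|_{C^\alpha}+\|\nabla\phi_\zeta\|_{L^2})$ for the conormal problem.

\begin{lemma}\label{compare}
There are absolute constants $C_0,e_0>0$ such that
$$
\II(\eta,\phi)-\frac12\int_{\Omega_\eta}|\nabla\phi|^2+\frac14\|1_{\Omega_\eta}\nabla\phi-1_{\Omega_\zeta}\nabla\phi_\zeta\|_{L^2}^2\leq\LL(\zeta)+C_0e
$$
for every state $(\eta,\phi)$ and nearly flat $\zeta$ with $e:=\|\eta-\zeta\|_{L^1}+\NN(\eta-\zeta)^{3/2}\leq e_0$.
\end{lemma}
{\bf Proof.} By density we may assume that $\phi\in C_0^\infty(\R^3)$. Put $G=\Omega_\zeta\cap\Omega_\eta$, $O=\Omega_\zeta\setminus\Omega_\eta$, $\psi=\phi-\phi_\zeta$ and $V=(1,0,0)+\nabla\phi_\zeta$. In view of \eqref{bulk} we have to integrate $-\phi_x-\frac12|\nabla\phi|^2$ over $\Omega_\eta$. On $\Omega_\eta\setminus G$ this quantity is at most $1-\frac14|\nabla\phi|^2$, and on $G$ it equals
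$$
\tfrac12|\nabla\phi_\zeta|^2-V\cdot\nabla\phi-\tfrac12|\nabla\psi|^2 .
$$
The field $V$ satisfies $|V|\leq2$ and $\int_{\Omega_\zeta}V\cdot\nabla\xi=0$ for $\xi\in C_0^\infty(\R^3)$, and hence for $\xi\in W^{1,1}(\Omega_\zeta)$. Apply Lemma \ref{fill}, noting that $\Gamma$ is empty if $e_0$ is small, and choose $\xi=\phi+\tilde\psi-\psi$. We obtain
\begin{align*}
-\int_GV\cdot\nabla\phi&=\int_{G\cap\omega}V\cdot\nabla(\tilde\psi-\psi)+\int_OV\cdot(\nabla\phi_\zeta+\nabla\tilde\psi)\\
&\leq C|\omega|^{1/2}\|\nabla\psi\|_{L^2(G)}+2|O|\ \leq\ \frac14\int_G|\nabla\psi|^2+Ce .
\end{align*}
The result follows because $\frac12\int_G|\nabla\phi_\zeta|^2\leq\LL(\zeta)$ and $|\Omega_\eta\setminus G|+\int_O|\nabla\phi_\zeta|^2\leq e$.\qed

\begin{theorem}\label{smooth}
Let $\mu<\mu_0$. For each $U=(\eta,\phi)\in S_\mu$ with $\EE(U)\leq3\mu$ there is a nearly flat $\zeta\neq0$ such that $\|\zeta\|_1^2\leq C\mu$ and
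$$
\EE(U)\geq\JJ_\mu(\zeta)+c\,d(U,U_\mu(\zeta))^2 .
$$
Furthermore $\LL$ is bounded on $\{\eta\in X:\KK(\eta)\leq3\mu_0\}$.
\end{theorem}
{\bf Proof.} Suppose that $\KK(\eta)\leq3\mu\leq3\mu_0$ and apply Lemma \ref{prox} with $\Lambda=36C_0$. Interpolation shows that $\zeta$ is nearly flat if $\mu_0$ is small, and \eqref{gain} gives
$$
\NN(w)\leq C\mu,\qquad C_0e\leq\mu/12+C\mu^{3/2}\leq\mu/6 .
$$
Lemma \ref{compare} implies that $\LL(\eta)\leq\LL(\zeta)+\mu/6\leq C\mu$, which proves the last assertion.

If $U\in S_\mu$ and $\EE(U)\leq3\mu$, then $\LL(\eta)\geq\mu/3$, so that $\nu:=\mu/\LL(\zeta)\leq6$. Apply Lemma \ref{compare} to $(\eta,\phi/\nu)$ and multiply by $\nu^2$ to obtain
$$
\frac12\int_{\Omega_\eta}|\nabla\phi|^2\geq\frac{\mu^2}{\LL(\zeta)}-36C_0e+\frac14\|1_{\Omega_\eta}\nabla\phi-\nu1_{\Omega_\zeta}\nabla\phi_\zeta\|_{L^2}^2 .
$$
Now add \eqref{gain}. The terms containing $\|w\|_{L^1}$ cancel and $\NN(w)^{3/2}$ is absorbed by $c\,\NN(w)$. It remains to note that $\|w\|_0+\|\nabla w\|_{L^1+L^2}\leq C\NN(w)^{1/2}$ when $\NN(w)\leq1$.\qed

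\subsection{Compactness and regularity}

\begin{theorem}\label{compact}
Let $\mu<\mu_0$. A minimising sequence for $\EE$ over $S_\mu$ which does not vanish has a subsequence which converges, after translations, to an element of $D_\mu$. If $\mu>\mu_\star$, no minimising sequence vanishes.
\end{theorem}
{\bf Proof.} By Theorem \ref{smooth} it suffices to consider a sequence $\{U_\mu(\zeta_n)\}$ with nearly flat profiles. If it vanishes, then $\|\zeta_n\|_{1,\infty}\to0$ by interpolation, and Lemma \ref{expand} gives
$$
\JJ_\mu(\zeta_n)\geq2\mu(\KK(\zeta_n)/\LL(\zeta_n))^{1/2}\geq2\nu_0\mu-o(1).
$$
Hence $\mu\leq\mu_\star$.

Otherwise we translate and extract a subsequence so that $\zeta_n\rightharpoonup\zeta\neq0$ in $H^1(\R^2)$ and $\LL(r_n)\to l$, where $r_n=\zeta_n-\zeta$. Suppose that $l>0$, and put $\mu_1=\mu\LL(\zeta)/(\LL(\zeta)+l)$ and $\mu_2=\mu-\mu_1$. Lemma \ref{split} and Proposition \ref{cmu}(ii) lead to the contradiction
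$$
c_\mu=\JJ_{\mu_1}(\zeta)+\lim_{n\to\infty}\JJ_{\mu_2}(r_n)>\frac{\mu_1}{\mu}c_\mu+\frac{\mu_2}{\mu}c_\mu .
$$
Thus $l=0$ and $c_\mu=\JJ_\mu(\zeta)+\lim\KK(r_n)$. It follows that $\zeta$ is a minimiser and that $r_n\to0$ in $H^1$, and hence also in $W^{1,\infty}$. Consequently $U_\mu(\zeta_n)\to U_\mu(\zeta)$.\qed

\begin{lemma}\label{regular}
Let $\mu<\mu_0$. Each element of $D_\mu$ has the form $U_\mu(\eta)$ with $\eta$ nearly flat. It is a smooth fully localised solitary wave with speed $\nu=\mu/\LL(\eta)$, and $\|\eta\|_j^2\leq C_j\mu$ for each $j$.
\end{lemma}
{\bf Proof.} Theorem \ref{smooth} gives the first assertion and the bound for $j=1$. The potential $\phi_\eta$ is of class $C^{1,\alpha}$ up to the boundary. Extend it across the surface and use it as a competitor in \eqref{defL}. For $\xi\in C_0^\infty(\R^2)$ this yields
$$
\LL(\eta+t\xi)\geq\LL(\eta)-t\int\xi\,\big(\partial_x\phi_\eta+\tfrac12|\nabla\phi_\eta|^2\big)\big|_{y=1+\eta}+o(t)
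$$
for both signs of $t$. The minimality of $\eta$ therefore implies that
$$
\eta-\beta\,\mathrm{div}\,DF(\nabla\eta)=-\nu^2\big(\partial_x\phi_\eta+\tfrac12|\nabla\phi_\eta|^2\big)\big|_{y=1+\eta},
$$
so that $(\eta,\nu\phi_\eta)$ is a travelling-wave solution of \eqref{WW}.

Applying local Schauder estimates alternately to this equation and to the Neumann problem for $\phi_\eta$, we obtain uniform bounds on all derivatives of $\eta$ and $\nabla\phi_\eta$. Both problems may now be regarded as linear, with smooth bounded coefficients. The usual $L^2$-estimates for them read
$$
\big\|\nabla\phi_\eta|_{y=1+\eta}\big\|_j\leq C_j\big(\|\eta\|_{j+1}+\|\nabla\phi_\eta\|_{L^2}\big),\qquad
\|\eta\|_{j+2}\leq C_j\big(\big\|\nabla\phi_\eta|_{y=1+\eta}\big\|_j+\|\eta\|_0\big)
$$
for $j\geq0$ (for $j=0$ the first is Rellich's inequality). Since $\|\nabla\phi_\eta\|_{L^2}\leq C\|\eta\|_1$, the bounds follow by induction.\qed

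\subsection{Large momentum}

\begin{proposition}\label{large}
If $\mu>0$ and $D_\mu$ is non-empty, then $\mu\leq Cc_\mu$. In particular $D_\mu$ is empty for all sufficiently large $\mu$.
\end{proposition}
{\bf Proof.} Let $(\eta,\phi)\in D_\mu$. Apply Lemma \ref{prox} with $\Lambda$ fixed so small that $\|\zeta\|_{1,\infty}\leq\frac14$, and take $\omega$ and $\Gamma$ from Lemma \ref{fill}. The quantities $\LL(\zeta)$, $\|\eta-\zeta\|_{L^1}$, $|\omega|$ and $|\Gamma|$ are all at most $Cc_\mu$. For $\psi\in C_0^\infty(\R^3)$ formula \eqref{bulk} gives
$$
|\II(\eta,\psi)-\II(\zeta,\tilde\psi)|\leq\int_{(\Omega_\eta\setminus\Omega_\zeta)\cup(\Omega_\eta\cap\omega)}|\nabla\psi|+\int_\omega|\nabla\tilde\psi|,
$$
while $|\II(\zeta,\tilde\psi)|\leq(2\LL(\zeta))^{1/2}\|\nabla\tilde\psi\|_{L^2(\Omega_\zeta)}$. Hence
\begin{equation}\label{Ibound}
\II(\eta,\psi)^2\leq Cc_\mu\left(\int_{\Omega_\eta}|\nabla\psi|^2+\int_\Gamma|\nabla\psi_\bb|^2\right).
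\end{equation}
The even extension of $\phi$ across $y=0$ is harmonic. Using a cut-off function and Poincar\'e's inequality, we can therefore approximate $\phi$ by test functions which differ from it by constants near $\Gamma\times\{y=0\}$. Thus \eqref{Ibound} holds for $\psi=\phi$, and it remains to prove that $\int_\Gamma|\nabla\phi_\bb|^2\leq Cc_\mu$.

Choose $\chi\in C_0^\infty(\R^2)$ with $0\leq\chi\leq1$, $\chi=1$ on $\Gamma$, $|\nabla\chi|\leq C$ and $|\mathrm{supp}\,\chi|\leq C|\Gamma|$. Along the curve $(\eta+t\chi,\phi(x,y-t\chi,z))$ the functional $\EE-\nu\II$, where $\nu=\mu/\LL(\eta)<1$, is stationary at $t=0$ (multiply the potential by a scalar to restore the constraint). The surface trace $\phi_\bb+\int_0^{1+\eta}\phi_y\dd y$ does not change along this curve, so that
$$
\frac12\int\chi|\nabla\phi_\bb|^2=\int_{\Omega_\eta}\phi_y(\nabla\chi\cdot\nabla'\phi+\nu\chi_x)-\nu\int\chi\,\partial_x\phi_\bb-\int\big(\eta\chi+\beta DF(\nabla\eta)\cdot\nabla\chi\big).
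$$
The volume of fluid above $\mathrm{supp}\,\chi$ is at most $C|\Gamma|+\|\eta\|_0^2$, and $|DF|\leq1$. The right-hand side is therefore at most $\frac14\int\chi|\nabla\phi_\bb|^2+Cc_\mu$, as required. The last assertion follows from Proposition \ref{cmu}(iv).\qed

\section{The momentum threshold}\label{threshold}

\subsection{Estimates for the nonlinear terms}

In this section $\beta_1\leq\beta<1/3$. The function
$$
T(\sigma)=\sqrt\sigma\coth\sqrt\sigma=1+\sum_{n=1}^\infty\frac{2\sigma}{\sigma+n^2\pi^2}=1+\frac\sigma3-\frac{\sigma^2}{45}+O(\sigma^3)
$$
is strictly concave, and $\nu_0^{-2}(1+\beta\sigma)$ is its tangent at $\sigma=\kappa^2$. Thus $\beta$ is the value at $\kappa^2$ of the decreasing function $T'/(T-\sigma T')$. In particular $\kappa$ is bounded, and
\begin{equation}\label{kappa}
\kappa^2=\left(\tfrac{45}2+o(1)\right)\left(\tfrac13-\beta\right),\qquad\nu_0\to1\qquad\mbox{as }\beta\uparrow\tfrac13 .
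\end{equation}
Write $k=|k|(\cos\theta,\sin\theta)$ and $\QQ(\eta):=2(\KK_2-\nu_0^2\LL_2)(\eta)=\int g|\hat\eta|^2\dd k$. Subtracting the series for $T$ from its tangent term by term, we find that
$$
\frac{g(k)}{\nu_0^2}=(|k|^2-\kappa^2)^2\sum_{n=1}^\infty\frac{2n^2\pi^2}{(\kappa^2+n^2\pi^2)^2(|k|^2+n^2\pi^2)}+T(|k|^2)\sin^2\theta .
$$
This formula has two consequences. The first is that
\begin{equation}\label{glower}
g(k)\geq c\left(\frac{(|k|^2-\kappa^2)^2}{1+|k|^2}+\sin^2\theta\right).
\end{equation}
The second, which uses $k_2^2=k_1^2\tan^2\theta$, is that
\begin{equation}\label{gapprox}
g(k)=(1+o(1))g_0(k),\qquad g_0(k)=\frac{(k_1^2-\kappa^2)^2}{45}+\frac{k_2^2}{k_1^2},
\end{equation}
uniformly as $\kappa+|k|+|\sin\theta|\to0$.

\begin{lemma}\label{GN}
One has $\|u\|_{L^4}^4\leq C\|u\|_0^2\QQ_0(u)$. Furthermore
\begin{equation}\label{L4}
\|m(D)\eta\|_{L^4}^4\leq C\|\eta\|_2^2\,\QQ(\eta)
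\end{equation}
for each $\eta\in H^2(\R^2)$ and each Fourier multiplier with $|m(k)|\leq1+|k|$.
\end{lemma}
{\bf Proof.} We use the level-set argument of Chemin \& Xu \cite{CX}. Inequality \eqref{glower} implies that $|\{g<t\}|\leq Ct$ for all $t>0$. The part of a function $u$ with frequencies in $\{g<t\}$ is therefore bounded by $C\sqrt t\|u\|_0$, which is at most $\lambda/2$ for $t=c\lambda^2/\|u\|_0^2$. Hence
$$
\|u\|_{L^4}^4=4\int_0^\infty\lambda^3|\{|u|>\lambda\}|\dd\lambda
\leq16\int_0^\infty\lambda\int_{\{g\geq c\lambda^2/\|u\|_0^2\}}|\hat u|^2\dd k\dd\lambda\leq C\|u\|_0^2\QQ(u).
$$
The same proof applies to $\QQ_0$, since the substitution $k\mapsto(k_1^2-1,k_2/k_1)$ shows that $|\{q<t\}|\leq\pi t$. The above estimate yields \eqref{L4} for frequencies in a fixed large disc. Outside this disc $g\geq c(1+|k|^2)$, and one uses the inequality $\|u\|_{L^4}^4\leq C\|u\|_0^2\|\nabla u\|_0^2$.\qed

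\begin{lemma}\label{cubic}
If $\eta\in H^2(\R^2)$ and $\|\eta\|_{1,\infty}\leq\frac12$, then $|\int\eta^3|\leq C\kappa^{-2}\|\eta\|_2\QQ(\eta)$ and
$$
\left|2(\KK-\nu_0^2\LL)(\eta)-\QQ(\eta)-\nu_0^2\int\eta^3\right|\leq C\big(\kappa^{-1}\|\eta\|_2+\|\eta\|_2^2\big)\QQ(\eta).
$$
\end{lemma}
{\bf Proof.} For each $y$ the components of $s(\eta)$ are given by multipliers to which \eqref{L4} applies. The quartic remainders in Lemma \ref{expand} are therefore $O(\|\eta\|_2^2\QQ(\eta))$.

Fix $c_0>0$ so small that $N=\{g<c_0\kappa^4\}$ lies in the two discs of radius $\kappa/4$ about $(\pm\kappa,0)$. No three points of $N$ sum to zero. It follows from \eqref{glower} that $|k|+|\sin\theta|\leq C\kappa$ on $N$, and that
\begin{equation}\label{offN}
1+|k|\leq C\kappa^{-2}g^{1/2},\qquad|k|+|\sin\theta|\leq C\kappa^{-1}g^{1/2}\qquad\mbox{outside }N
\end{equation}
(consider $|k|\leq2\kappa$ and $|k|>2\kappa$ separately).

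Consider an integral $\int\prod_{j=1}^3m_j(D)\eta$ with $|m_j|\leq C(1+|k|)$, and split each factor into an inner part, with frequencies in $N$, and an outer part. Every non-zero term contains an outer factor. Estimating this factor in $L^2$ by \eqref{offN}, and the other two in $L^4$ by \eqref{L4}, we obtain the bound $C\kappa^{-2}\|\eta\|_2\QQ(\eta)$.

If in addition $|m_1|\leq C(|k|+|\sin\theta|)$, this bound improves by a factor of $\kappa$. Indeed, when the first factor is outer we estimate it in $L^2$ using the second inequality in \eqref{offN}, and when it is inner its symbol is $O(\kappa)$. The symbols of $\partial_x$, $K^0-1$ and $L^0$ satisfy the additional condition, and
$$
2\LL_3(\eta)+\int\eta^3=\int\eta\left\{\eta_x^2-(K^0\eta-\eta)(K^0\eta+\eta)-(L^0\eta)^2\right\}.\eqno\Box
$$

The identity
$$
\JJ_\mu(\eta)-2\nu_0\mu=\KK(\eta)-\nu_0^2\LL(\eta)+\frac{(\mu-\nu_0\LL(\eta))^2}{\LL(\eta)}
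$$
shows that every minimiser satisfies $\KK(\eta)\leq\nu_0^2\LL(\eta)$. It also shows that
\begin{equation}\label{test}
\KK(\eta)<\nu_0^2\LL(\eta)\quad\Rightarrow\quad\mu_\star\leq\nu_0\LL(\eta).
\end{equation}

\begin{corollary}\label{lower}
The threshold satisfies $\mu_\star\geq\min\{\mu_0,c\kappa^4\}$.
\end{corollary}
{\bf Proof.} For each $\mu\in(\mu_\star,\mu_0)$ there is a minimiser $\eta$ (Theorem \ref{compact}). Since $\QQ(\eta)>0$, Lemmata \ref{regular} and \ref{cubic} give $1\leq C(\kappa^{-2}\mu^{1/2}+\mu)$.\qed

\subsection{The limit $\beta\uparrow1/3$}

The following properties of the quotient \eqref{model} are established in Appendix B.

\begin{lemma}\label{gap}
\begin{itemize}
\item[(i)] One has $m_\star<10.48$.
\item[(ii)] There exists $c>0$ such that $\QQ_0(u)\geq c\|u\|_0^2$ whenever $\RR(u)\leq10.6$.
\end{itemize}
\end{lemma}

Put $a=\kappa^4/45$ and $\tau=45^{-3/2}\kappa^4$. The scaling $\eta(x,z)=a\,u(\kappa x,\kappa^3z/\sqrt{45})$ gives
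\begin{equation}\label{scale}
\|\eta\|_0^2=\tau\|u\|_0^2,\qquad\int g_0|\hat\eta|^2\dd k=a\tau\QQ_0(u),\qquad\int\eta^3=a\tau\int u^3 .
\end{equation}

\begin{theorem}\label{limit}
One has $\mu_\star/\tau\to m_\star/2$ as $\beta\uparrow1/3$. Furthermore, there exists $\beta_\star\in(\beta_1,1/3)$ such that for $\beta\in(\beta_\star,1/3)$ the set $D_{\mu_\star}$ is non-empty and its elements satisfy $\|\eta\|_\infty\geq c\kappa^4$.
\end{theorem}
{\bf Proof.} \emph{Upper bound.} Let $m>m_\star$. By density and Lemma \ref{GN} there is a real function $u$ with $\hat u\in C_0^\infty(\{k_1\neq0\})$ and $\RR(u)<m$. Normalise it so that $\|u\|_0^2=m$ and $\int u^3<0$; then $\QQ_0(u)+\int u^3<0$. The corresponding profile has $\|\eta\|_3=O(\kappa^2)$, so that \eqref{gapprox}, \eqref{scale} and Lemmata \ref{expand}, \ref{cubic} yield
$$
2(\KK-\nu_0^2\LL)(\eta)=a\tau\left(\QQ_0(u)+\int u^3+o(1)\right)<0,\qquad\LL(\eta)=(\tfrac12m+o(1))\tau .
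$$
It follows from \eqref{test} that $\limsup\mu_\star/\tau\leq m_\star/2$. In particular $\mu_\star<5.25\tau<\mu_0$ for small $\kappa$, by Lemma \ref{gap}(i).

\emph{Lower bound.} Let $\eta$ be any minimiser with $\mu\leq5.25\tau$, so that $\|\eta\|_3\leq C\kappa^2$. All the following estimates are uniform over such minimisers. The inequalities $\KK+\mu^2/\LL\leq2\mu$ and $\LL\leq(1+o(1))\KK$ imply that $\KK(\eta)=(1+o(1))\mu$, whence
$$
\|\eta\|_0^2\leq(2+o(1))\mu .
$$
Since $\KK(\eta)\leq\nu_0^2\LL(\eta)$, Lemma \ref{cubic} gives
\begin{equation}\label{neg}
-\int\eta^3\geq(1-C\kappa)\QQ(\eta).
\end{equation}
Let $\eta_1$ be the part of $\eta$ with frequencies in $\{g\leq\kappa^2\}$; by \eqref{glower}, estimate \eqref{gapprox} is valid on this set. Because $\|\eta-\eta_1\|_0^2\leq\kappa^{-2}\QQ(\eta)$, we find from \eqref{L4} that
$$
\left|\int\eta^3-\int\eta_1^3\right|\leq C\kappa^{-1}\|\eta\|_2\QQ(\eta)\leq C\kappa\QQ(\eta).
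$$
The function $u$ corresponding to $\eta_1$ under our scaling is therefore non-zero and satisfies $|\int u^3|\geq(1-o(1))\QQ_0(u)$. Consequently
\begin{equation}\label{Rbound}
m_\star\leq\RR(u)\leq(2+o(1))\mu/\tau .
\end{equation}
Minimisers exist for all $\mu\in(\mu_\star,5.25\tau]$, and letting $\mu\downarrow\mu_\star$ proves the first assertion.

\emph{Attainment.} For small $\kappa$ inequality \eqref{Rbound} gives $\RR(u)\leq10.6$. Lemma \ref{gap}(ii) then shows that $\QQ(\eta_1)\geq c\kappa^4\|\eta_1\|_0^2$, and hence $\QQ(\eta)\geq c\kappa^4\|\eta\|_0^2$. Combining this estimate with \eqref{neg}, we conclude that $\|\eta\|_\infty\geq c\kappa^4$ for every minimiser with $\mu\leq5.25\tau$.

Now fix $\beta$ and choose minimisers $\eta_n$ of $\JJ_{\mu_n}$, where $\mu_n\downarrow\mu_\star>0$. Since $\JJ_{\mu_\star}(\eta_n)\leq c_{\mu_n}\to c_{\mu_\star}$, the states $U_{\mu_\star}(\eta_n)$ form a minimising sequence. It does not vanish, because $\|\eta_n\|_\infty\geq c\kappa^4$ and $|\nabla\eta_n|\leq1$. Theorem \ref{compact} shows that $D_{\mu_\star}$ is non-empty.\qed

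\noindent{\bf Proof of Theorem \ref{main}.} Part (iv) is contained in Corollary \ref{mustar} and Proposition \ref{large}. Part (iii) follows from Corollaries \ref{mustar} and \ref{lower}, Lemma \ref{gap}(i), Theorem \ref{limit} and \eqref{kappa}. Here we use that $\beta_1$ and $\beta_2$ are arbitrary, and that Corollary \ref{lower} forces $m_\star>0$.

By Corollary \ref{lower} we may reduce $\mu_0$ once more so that $\mu_\star(\beta)\geq\mu_0$ for $\beta\in[\beta_1,\beta_\star]$. The case $\mu=\mu_\star(\beta)\in(0,\mu_0)$ then arises only for $\beta\in(\beta_\star,1/3)$. Parts (i) and (ii) now follow from Theorems \ref{compact} and \ref{limit}, Lemma \ref{regular}, Proposition \ref{cmu}(iii) and Corollary \ref{mustar}.\qed

\section{Energetic stability}\label{stability}

\begin{lemma}\label{cont}
The functionals $\EE$ and $\II$ are continuous with respect to $d$ at each point of $D_\mu$, $\mu<\mu_0$.
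\end{lemma}
{\bf Proof.} The result for $\EE$ follows from $|F(p+\tilde p)-F(p)|\leq\min\{|\tilde p|,|p||\tilde p|+|\tilde p|^2\}$. Suppose that $(\eta_n,\phi_n)\to(\eta,\phi)\in D_\mu$ and take $\psi\in C_0^\infty(\R^3)$. Formula \eqref{bulk} shows that $\II(\eta_n,\psi)\to\II(\eta,\psi)$. Since $\LL(\eta_n)$ is bounded (Theorem \ref{smooth}),
$$
\limsup_{n\to\infty}|\II(\eta_n,\phi_n-\psi)|\leq C\limsup_{n\to\infty}\|\nabla(\phi_n-\psi)\|_{L^2(\Omega_{\eta_n})}=C\|\nabla(\phi-\psi)\|_{L^2(\Omega_\eta)},
$$
and the right-hand side can be made arbitrarily small.\qed

\noindent{\bf Proof of Theorem \ref{stab}.} No sequence in $D_\mu$ vanishes, by Theorem \ref{compact} if $\mu>\mu_\star$ and by Theorem \ref{limit} if $\mu=\mu_\star$. Hence $D_\mu$ is compact modulo translations, and there exists $\varepsilon_0>0$ such that $\sup_p\|\eta\|_{L^2(B_1(p))}\geq2\varepsilon_0$ on $D_\mu$. It suffices to treat $\varepsilon<\varepsilon_0$.

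If the theorem is false, there are admissible curves $U_n$ with $d(U_n(0),D_\mu)\to0$ and, by continuity, times $t_n$ with $d(U_n(t_n),D_\mu)=\varepsilon$. Compactness and Lemma \ref{cont} give $\EE(U_n(0))\to c_\mu$ and $\II(U_n(0))\to2\mu$. Multiply the potential of $U_n(t_n)$ by $2\mu/\II(U_n(0))$, which tends to $1$. The result is a minimising sequence in $S_\mu$ whose distance from $D_\mu$ tends to $\varepsilon$. It does not vanish, because $\varepsilon<\varepsilon_0$, and this contradicts Theorem \ref{compact}. (This is the argument of Cazenave \& Lions \cite{CL}, localised near $D_\mu$.)\qed

\section*{Appendix A: Proof of Lemma \ref{fill}}

The map $y\mapsto y/(1+\zeta)$ is bi-Lipschitz with absolute constants. We may therefore replace $\Omega_\zeta$ by $\Sigma$, and $\Omega_\zeta\setminus\Omega_\eta$ by
$$
O=\Sigma\cap\{y\geq b\},\qquad b=1+\frac{w}{1+\zeta}>0 .
$$
Where $b<1$ one has $|\nabla b|\leq\frac43|\nabla w|+\frac13$. Let $\sigma$ be surface measure on the part of $\Sigma\cap\{y=b\}$ which lies above $\{|\nabla w|>1\}$; on the remaining part the area element is at most $2$. Note that $|O|\leq C\|w\|_{L^1}$ and $\sigma(\R^3)\leq C\NN(w)$.

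\emph{The exceptional set.} Fix a small absolute constant $\epsilon$. Let $W$ be the open set of points $p\in\R^3$ for which
$$
|O\cap B_r(p)|>\epsilon r^3\qquad\mbox{or}\qquad\sigma(B_r(p))>\epsilon r^2
$$
for some $r\in(0,50]$, and put $\omega=W\cap\Sigma$. This set contains the interior of $O$. Disjoint balls of the first kind have $\sum r_i^3\leq C|O|$. Disjoint balls of the second kind have $\sum r_i^2\leq C\NN(w)$ and $r_i\leq C\min\{1,\NN(w)^{1/2}\}$. Vitali's covering lemma thus gives the bound for $|\omega|$.

Tile $W\cap\bar\Sigma$ by the maximal closed dyadic cubes $Q\subset\bar\Sigma$ of side $\ell\leq1$ with $\dist(Q,\R^3\setminus W)\geq20\ell$. Call $Q$ \emph{small} if $\ell<1$; in this case $\dist(Q,\R^3\setminus W)<44\ell$. The sides of touching cubes therefore differ by a factor of at most $2$, and the concentric cubes $5Q$ have bounded overlap. If $Q$ is small, then $5Q\subset B_{50\ell}(p)$ for some $p\notin W$, so that
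\begin{equation}\label{good}
|O\cap5Q|\leq C\epsilon\ell^3,\qquad\sigma(5Q)\leq C\epsilon\ell^2 .
\end{equation}
For a unit cube $Q$ let $\Gamma_Q$ be the horizontal projection of $3Q$, and let $\Gamma$ be the union of these squares.

Define $m_Q$ to be a median of $\psi$ on $Q$ if $Q$ is small, and the mean of $\psi$ over the bottom face of $Q$ otherwise. Take a Whitney partition of unity $\{\chi_Q\}$ with $|\nabla\chi_Q|\leq C/\ell$, such that $\chi_Q$ vanishes on the cubes which do not touch $Q$. Put $\tilde\psi=\sum\chi_Qm_Q$ in $\omega$ and $\tilde\psi=\psi$ elsewhere. Each $m_Q$ is a value taken by $\psi$ on $Q$. Hence $\nabla\tilde\psi$ is bounded in $\omega$ and $|\tilde\psi-\psi|\leq C\,\mathrm{Lip}(\psi)\min\{1,\dist(\cdot,\R^3\setminus W)\}$, so that $\tilde\psi$ is Lipschitz. Furthermore
\begin{equation}\label{whitney}
\int_Q|\nabla\tilde\psi|^2\leq C\ell\max\{|m_Q-m_{Q'}|^2:\ Q'\mbox{ touches }Q\}.
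\end{equation}

\emph{Two small cubes.} Suppose that $Q$ and $Q'$ are small and touch. Let $R$ be the open box obtained from $5Q\cap\Sigma$ by removing its top layer of thickness $\ell/8$. It contains at least three quarters of each of $Q$ and $Q'$. A vertical line which meets $O\cap R$ meets $O\cap5Q$ in a segment of length at least $\ell/8$. By \eqref{good} the projection of $O\cap R$ therefore has area at most $C\epsilon\ell^2$, and $\mathcal H^2(\partial O\cap R)\leq C\epsilon\ell^2$.

For $t$ strictly between $m_Q$ and $m_{Q'}$, the set $\{\psi>t\}\setminus O$ and its complement each occupy a volume of at least $c\ell^3$ in $R$. The relative isoperimetric inequality gives
$$
c\ell^2\leq\mathcal H^2(\{\psi=t\}\cap R\setminus O)+C\epsilon\ell^2 .
$$
For small $\epsilon$ the last term can be absorbed, and the coarea formula yields
$$
\ell|m_Q-m_{Q'}|^2\leq C\ell^{-3}\left(\int_{R\setminus O}|\nabla\psi|\right)^2\leq C\int_{5Q\cap\Sigma\setminus O}|\nabla\psi|^2 .
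$$

\emph{A unit cube.} Suppose that $Q$ is a unit cube and $Q'$ touches it. Each point of $\Sigma\setminus O$ is joined to the bottom by a vertical segment in $\Sigma\setminus O$. Integrating along these segments and using Poincar\'e's inequality on $\Gamma_Q$, we find that
$$
\int_{\Gamma_Q}|\psi_\bb-m_Q|^2+\int_{3Q\cap\Sigma\setminus O}|\psi-m_Q|^2\leq C\int_{3Q\cap\Sigma\setminus O}|\nabla\psi|^2+C\int_{\Gamma_Q}|\nabla\psi_\bb|^2 .
$$
The left-hand side is at least $c|m_Q-m_{Q'}|^2$. This is clear if $Q'$ is a unit cube. If $Q'$ has side $\frac12$, it holds because $|\psi-m_Q|\geq|m_{Q'}-m_Q|$ on half of $Q'$ and $|O\cap Q'|\leq C\epsilon$.

Inserting these estimates into \eqref{whitney} and summing over $Q$ completes the proof.\qed

\section*{Appendix B: Proof of Lemma \ref{gap}}

(i) Let
$$
(f_1,\ldots,f_9)=(26,32,50,70,33,11,5,2,1),
$$
and define $P(x)=2\sum f_n\cos(nx/4)$ for $|x|\leq4\pi$ and $P(x)=0$ otherwise. Since $\sum(-1)^nf_n=0$, the function $P$ belongs to $H^2(\R)$. Its primitive $8\sum n^{-1}f_n\sin(nx/4)$ also vanishes at $x=\pm4\pi$. One calculates
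$$
\sum f_n^2=10340,\qquad\sum(n^2-16)^2f_n^2=599331,\qquad\sum n^{-2}f_n^2<1563.54 .
$$
The sums $\sum_{i+j=n}f_if_j$ for $n=2,\ldots,9$ are
$$
676,\ 1664,\ 3624,\ 6840,\ 8696,\ 9684,\ 9164,\ 6144,
$$
so that $\sum_{i+j\leq9}f_if_jf_{i+j}=752780$. The function $Z(z)=\mathrm{sech}^2(z/5)$ has $\int Z^2=20/3$, $\int Z_z^2=16/75$ and $\int Z^3=16/3$. By orthogonality on $[-4\pi,4\pi]$, the product $u=P(x)Z(z)$ satisfies
$$
\|u\|_0^2=16\pi\cdot\frac{206800}3,\qquad\int u^3=48\pi\cdot752780\cdot\frac{16}3=16\pi\cdot12044480,
$$
$$
\QQ_0(u)<16\pi\left(\frac{20}3\cdot\frac{599331}{256}+\frac{16}{75}\cdot16\cdot1563.54\right)<16\pi\cdot20945 .
$$
Therefore
$$
\RR(u)<16\pi\cdot\frac{206800}{3}\left(\frac{20945}{12044480}\right)^2=10.478\ldots<10.48 .
$$

(ii) \emph{Step 1: a one-dimensional inequality.} Suppose that $f\in H^1(\R)$ is real. Put $\varrho=f^2$ and let $\mathsf H$ be the Hilbert transform. The identity $\int(\varrho+\ii\mathsf H\varrho)^3=0$ gives $3\int\varrho(\mathsf H\varrho)^2=\int\varrho^3$ (a fact also used in the theory of the Calogero-Moser derivative Schr\"odinger equation \cite{GL}). Sz.-Nagy's sharp inequality \cite{N} states that $\int f^6\leq4\pi^{-2}\|f\|_0^4\|f'\|_0^2$. Hence
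\begin{equation}\label{oneD}
\int|t||\hat\varrho(t)|^2\dd t=-2\int ff'\,\mathsf H\varrho\leq\frac2{\sqrt3}\|f'\|_0\left(\int f^6\right)^{1/2}\leq\frac4{\sqrt3\,\pi}\|f\|_0^2\|f'\|_0^2 .
\end{equation}

\emph{Step 2: a bound for the Davey-Stewartson functional.} We claim that each $A\in H^1(\R^2,\mathbb C)$ satisfies
\begin{equation}\label{DS}
\int_{\R^2}M|\hat\rho|^2\dd k\leq\gamma\|A\|_0^2\big(4\|A_x\|_0^2+\|A_z\|_0^2\big),\qquad\gamma=\frac{4953}{2420\sqrt3\,\pi},
\end{equation}
where $\rho=|A|^2$ and $M=\frac12+9\cos^2\theta$.

Write $e_\theta=(\cos\theta,\sin\theta)$ and $f(t)^2=\int\rho(te_\theta+re_\theta^\perp)\dd r$. In this integral $te_\theta$ may be replaced by $tv$, for any vector $v$ with $v\cdot e_\theta=1$. It follows that $\|f\|_0=\|A\|_0$ and $\|f'\|_0\leq\|v\cdot\nabla A\|_0$. Because $\hat\rho(te_\theta)=(2\pi)^{-1/2}\FF[f^2](t)$, inequality \eqref{oneD} gives
$$
\int_{\R^2}M|\hat\rho|^2\dd k=\int_0^\pi M\int_\R|t||\hat\rho(te_\theta)|^2\dd t\dd\theta
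\leq\frac{2\|A\|_0^2}{\sqrt3\,\pi^2}\int_0^\pi M\,\|v(\theta)\cdot\nabla A\|_0^2\dd\theta .
$$
Choose $v=(\lambda^2\cos\theta,\sin\theta)/(\lambda^2\cos^2\theta+\sin^2\theta)$ with $\lambda=6/5$. Then $\int_0^\pi Mv_1v_2\dd\theta=0$ by symmetry, and using $\tan\theta$ as the variable of integration one finds that
$$
\int_0^\pi Mv_1^2\dd\theta=\frac{\pi\lambda}2\left(\frac12+\frac{9(1+2\lambda)}{(1+\lambda)^2}\right)=\frac{4953\pi}{1210},
$$
$$
\int_0^\pi Mv_2^2\dd\theta=\frac\pi{2\lambda}\left(\frac12+\frac9{(1+\lambda)^2}\right)=\frac{2855\pi}{2904}.
$$
The second number is less than a quarter of the first, and \eqref{DS} follows.

\emph{Step 3: wave packets.} Suppose that (ii) is false. Since $\RR$ is homogeneous of degree zero, there is a sequence of functions $u$ with $\|u\|_0=1$, $\RR(u)\leq10.6$ and $E:=\QQ_0(u)\to0$. Fix a small $r>0$ and write $u=u_1+u_2$, where
$$
u_1=A\e^{\ii x}+\bar A\e^{-\ii x}
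$$
is the part of $u$ with frequencies within distance $r$ of $(\pm1,0)$. Put $E_j=\QQ_0(u_j)$, so that $E=E_1+E_2$. We have
$$
\|A\|_0^2\leq\tfrac12,\qquad E_1=(2+O(r))\big(4\|A_x\|_0^2+\|A_z\|_0^2\big),\qquad\|u_2\|_0^2\leq C_rE .
$$
Lemma \ref{GN} gives $\|u_1\|_{L^4}\leq CE^{1/4}$ and $\|u_2\|_{L^4}\leq C_rE^{1/2}$. Since $\int u_1^3=0$, it follows that
$$
\left|\int u^3-3\int u_1^2u_2\right|\leq\|3u_1+u_2\|_{L^4}\|u_2\|_{L^4}\|u_2\|_0\leq C_rE^{5/4}.
$$
The three terms in $u_1^2=2\rho+A^2\e^{2\ii x}+\bar A^2\e^{-2\ii x}$ have frequencies within distance $2r$ of $0$ and $(\pm2,0)$. In these discs $1/q\leq(1+O(r))\cos^2\theta$ and $1/q\leq\frac19+O(r)$ respectively. Using $\|A^2\|_0=\|\rho\|_0$ and \eqref{DS}, we obtain
$$
\int\frac{|\FF[u_1^2]|^2}q\dd k\leq\left(\frac49+O(r)\right)\int M|\hat\rho|^2\dd k\leq\left(\frac\gamma9+O(r)\right)E_1 .
$$
The Cauchy-Schwarz inequality now yields
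$$
3\left|\int u_1^2u_2\right|\leq\big((\gamma+O(r))E_1E_2\big)^{1/2}\leq\tfrac12(\gamma+O(r))^{1/2}E .
$$
Letting first $E\to0$ and then $r\to0$, we arrive at the contradiction
$$
\liminf\RR(u)\geq\frac4\gamma=10.634\ldots>10.6 .\eqno\Box
$$

\begin{thebibliography}{99}
\bibitem{AC} T. R. Akylas \& Y. Cho, On the stability of lumps and wave collapse in water waves, \emph{Phil. Trans. R. Soc. A} {\bf 366} (2008).
\bibitem{BL} H. Brezis \& E. Lieb, A relation between pointwise convergence of functions and convergence of functionals, \emph{Proc. Amer. Math. Soc.} {\bf 88} (1983).
\bibitem{B} B. Buffoni, Existence and conditional energetic stability of capillary-gravity solitary water waves by minimisation, \emph{Arch. Rational Mech. Anal.} {\bf 173} (2004).
\bibitem{BGSW} B. Buffoni, M. D. Groves, S. M. Sun \& E. Wahl\'en, Existence and conditional energetic stability of three-dimensional fully localised solitary gravity-capillary water waves, \emph{J. Differential Equations} {\bf 254} (2013); arXiv:1108.1890.
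\bibitem{BGW} B. Buffoni, M. D. Groves \& E. Wahl\'en, A variational reduction and the existence of a fully localised solitary wave for the three-dimensional water-wave problem with weak surface tension, \emph{Arch. Rational Mech. Anal.} {\bf 228} (2018).
\bibitem{CCS} F. Cagnetti, A. Chambolle \& L. Scardia, Korn and Poincar\'e-Korn inequalities for functions with a small jump set, \emph{Math. Ann.} {\bf 383} (2022).
\bibitem{CL} T. Cazenave \& P.-L. Lions, Orbital stability of standing waves for some nonlinear Schr\"odinger equations, \emph{Commun. Math. Phys.} {\bf 85} (1982).
\bibitem{CX} J.-Y. Chemin \& C.-J. Xu, Inclusions de Sobolev en calcul de Weyl-H\"ormander et champs de vecteurs sous-elliptiques, \emph{Ann. Sci. \'Ecole Norm. Sup.} {\bf 30} (1997).
\bibitem{DCL} E. De Giorgi, M. Carriero \& A. Leaci, Existence theorem for a minimum problem with free discontinuity set, \emph{Arch. Rational Mech. Anal.} {\bf 108} (1989).
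\bibitem{FJMM} A. J. Fern\'andez, L. Jeanjean, R. Mandel \& M. Mari\c{s}, Non-homogeneous Gagliardo-Nirenberg inequalities in $\R^N$ and application to a biharmonic non-linear Schr\"odinger equation, \emph{J. Differential Equations} {\bf 330} (2022).
\bibitem{FM} N. Fusco \& M. Morini, Equilibrium configurations of epitaxially strained elastic films: second order minimality conditions and qualitative properties of solutions, \emph{Arch. Rational Mech. Anal.} {\bf 203} (2012).
\bibitem{GL} P. G\'erard \& E. Lenzmann, The Calogero-Moser derivative nonlinear Schr\"odinger equation, \emph{Commun. Pure Appl. Math.} {\bf 77} (2024).
\bibitem{GT} D. Gilbarg \& N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd edn., Springer, 1983.
\bibitem{GS} M. D. Groves \& S. M. Sun, Fully localised solitary-wave solutions of the three-dimensional gravity-capillary water-wave problem, \emph{Arch. Rational Mech. Anal.} {\bf 188} (2008).
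\bibitem{GLLWY} C. Gui, S. Lai, Y. Liu, J. Wei \& W. Yang, Stability of solitary capillary-gravity water waves in three dimensions, arXiv:2511.06629.
\bibitem{L} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, parts 1 and 2, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 1} (1984).
\bibitem{N} B. Sz.-Nagy, \"Uber Integralungleichungen zwischen einer Funktion und ihrer Ableitung, \emph{Acta Sci. Math. (Szeged)} {\bf 10} (1941).
\bibitem{WM} Z. Wang \& P. A. Milewski, Dynamics of gravity-capillary solitary waves in deep water, \emph{J. Fluid Mech.} {\bf 708} (2012).
\end{thebibliography}

\end{document}
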